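\documentclass[12pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathcal H}
\newcommand{\GG}{\mathcal G}
\newcommand{\bx}{\mathbf x}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\br}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\tr}{tr}
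\DeclareMathOperator{\dist}{dist}

\numberwithin{equation}{section}
\allowdisplaybreaks

\title[The Coulomb gas on a curve with corners]
{The constant term for the Coulomb gas on a curve with corners}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 60B20; Secondary 30C55, 47B35, 82B05}
\keywords{Coulomb gas, Grunsky operator, Mellin transform,
sampled-ratio matrix, circular $\beta$-ensemble}

\begin{document}

\begin{abstract}
We determine, up to $o(1)$ and at every inverse temperature $\beta>0$,
the free energy of the Coulomb gas on a piecewise analytic Jordan curve
with corners. Relative to the circle, the partition function is
asymptotic to $Cn^\kappa$, where $\kappa$ is the exponent conjectured by
Johansson and Viklund. The constant $C$ is a renormalized Gaussian
integral built from the Grunsky operator, multiplied by one universal
factor for each corner. The formula allows a smooth weight, and so gives
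a central limit theorem for linear statistics. The large scales are
computed by a discrete Mellin calculus for sampled-ratio matrices. A
resampling argument separates them from the microscopic scale.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\eta$ be a rectifiable Jordan curve of logarithmic capacity one,
with equilibrium measure $\mu$. For $\beta>0$ and a real function $f$,
put
\[
 Z_n(\eta,f)=\frac1{n!}\int_{\eta^n}\prod_{j<k}|\zeta_j-\zeta_k|^\beta
 \prod_{j=1}^n e^{f(\zeta_j)}\,|d\zeta_j|,
 \qquad Z_n(\eta)=Z_n(\eta,0).
\]
This is the partition function of $n$ equal charges confined to $\eta$.
On the unit circle $\T$ the gas is the circular $\beta$-ensemble.

For curves of class $C^{12+\eps}$, Courteaut and Johansson \cite{CJ}
proved that
\begin{equation}\label{eq:smooth}
 \log\frac{Z_n(\eta)}{Z_n(\T)}\longrightarrow
 \frac1{24}I^L(\eta)+\frac{Q^2}{8}I^F(\eta),
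 \qquad Q=\sqrt{\frac\beta2}-\sqrt{\frac2\beta}.
\end{equation}
Here $I^L$ is the Loewner energy and $I^F$ the Fekete--Pommerenke
energy, in the notation of \cite{JV}. A single corner makes both
energies infinite.

By a \emph{curve with corners} we mean a Jordan curve of capacity one
made of $m\ge1$ arcs, each analytic up to and including its endpoints.
The arcs meet at interior angles $\pi\alpha_p$, where $0<\alpha_p<2$
and $\alpha_p\ne1$. Put $\gamma_p=2-\alpha_p$ and
\begin{equation}\label{eq:kappa}
 \kappa=\frac1{12}\sum_{p=1}^m\Bigl(\alpha_p+\frac1{\alpha_p}-2\Bigr)
 +\frac{Q^2}4\sum_{p=1}^m\Bigl(\gamma_p+\frac1{\gamma_p}-2\Bigr).
\end{equation}
Johansson and Viklund \cite[\S1.3]{JV} conjectured that the left side of
\eqref{eq:smooth} is then $(\kappa+o(1))\log n$. They compared the
problem with Fisher--Hartwig asymptotics. A theorem of that type should
also produce a constant term, and this is the subject of the present
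paper.

\begin{theorem}[Existence of the constant]\label{thm:limit}
For every curve with corners and every $\beta>0$, the limit
\[
 \lim_{n\to\infty}n^{-\kappa}\,\frac{Z_n(\eta)}{Z_n(\T)}
\]
exists and belongs to $(0,\infty)$. In particular, the
Johansson--Viklund conjecture holds.
\end{theorem}

\subsection{The Grunsky matrix as a sampled-ratio matrix}
Let $g(z)=z+O(1)$ map $\{|z|>1\}$ conformally onto the exterior of
$\eta$, and let $\zeta^*_p=g(z_p)$ be the corners. The Grunsky matrix
$B=(b_{kl})$ is defined by
\[
 \log\frac{g(z)-g(w)}{z-w}
 =-\sum_{k,l\ge1}\frac{b_{kl}}{\sqrt{kl}}\,z^{-k}w^{-l}.
\]
It is symmetric, and $\kappa_0=\|B\|<1$ because $\eta$ is a quasicircle
\cite[\S9.4]{Pom}. By \cite[Theorem~1.7]{JV}, for some $c>0$,
\begin{equation}\label{eq:grunsky}
 b_{kl}=\frac1{\sqrt{kl}}\Bigl(\sum_{p=1}^m z_p^{k+l}\,
 h_p\Bigl(\log\frac lk\Bigr)+O\bigl(\max(k,l)^{-c}\bigr)\Bigr),
\end{equation}
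where
\begin{equation}\label{eq:symbol}
 h_p(\tau)=\frac{\gamma_p}{2\pi}\,
 \frac{\sin\pi(\gamma_p-1)}{\cosh\gamma_p\tau+\cos\pi(\gamma_p-1)},
 \qquad
 \widehat h_p(\gamma_ps)=\frac{\sinh\pi(\gamma_p-1)s}{\sinh\pi s}.
\end{equation}

Each corner thus contributes, up to a modulation, a sampled-ratio matrix
in the sense of Bellavita and Stylogiannis \cite{BS}. To study the
Ces\`aro operator, they showed that such matrices multiply like
continuous Mellin convolutions modulo Hilbert--Schmidt operators. Their
method is to write the defect as a lattice sum minus an integral and to
bound it by a variation. We apply this idea to products of arbitrary
length, and obtain a power saving that is strong enough to detect
constant terms.

\subsection{The asymptotic formula}
Let $\HH$ be $\ell^2(\mathbb N;\C)$, regarded as a real Hilbert space
with $\ip uv=\Re\sum\bar u_kv_k$. Define a symmetric operator on $\HH$
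by $Ku=\overline{Bu}$, and let $R_t=\operatorname{diag}(e^{-tk})$. Let
$f\in C^\infty(\C)$ be real. Define a sequence $d=d^0+d^f$ by
\begin{equation}\label{eq:d}
\begin{split}
 \Bigl(1-\frac\beta2\Bigr)\log|g'(z)|
 &=\Re\sum_{k\ge1}\sqrt{\beta/k}\;d^0_k\,z^k,\\
 f(g(z))-\int f\,d\mu
 &=\Re\sum_{k\ge1}\sqrt{\beta/k}\;d^f_k\,z^k,\qquad z\in\T.
\end{split}
\end{equation}
For a symmetric trace class operator $M$ on $\HH$ with $\|M\|<1$, and
for $v\in\HH$, write
\[
 \Theta[M,v]=\det(I+M)^{-1/2}
 \exp\Bigl(\tfrac12\ip v{(I+M)^{-1}v}\Bigr).
\]
Finally put $K_t=R_tKR_t$, $d_t=R_td$ and $\Theta(t)=\Theta[K_t,d_t]$.
When $f=0$, $\log\Theta(t)$ is the right side of \eqref{eq:smooth} for
the equipotential $e^{-t}g(e^t\T)$; see \cite[Theorem~1.1]{CJ}.

\begin{theorem}[Free energy at a corner]\label{thm:main}
For each $\beta>0$ there are numbers $c_\beta(\alpha)>0$, depending only
on $\beta$ and $\alpha$, with the following property. For every curve
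with corners and every real $f\in C^\infty(\C)$, the renormalized energy
\[
 \mathcal E(\eta,f)=\lim_{t\downarrow0}\bigl(\log\Theta(t)+\kappa\log t\bigr)
\]
exists and is finite, and
\[
 \log\frac{Z_n(\eta,f)}{Z_n(\T)}
 =n\int f\,d\mu+\kappa\log n+\mathcal E(\eta,f)
 +\sum_{p=1}^m\log c_\beta(\alpha_p)+o(1).
\]
\end{theorem}

Theorem~\ref{thm:limit} is the case $f=0$. The corner factors do not
depend on $f$, and this has the following consequence.

\begin{corollary}[Linear statistics]\label{cor:clt}
For the unweighted gas on a curve with corners,
$\sum_jf(\zeta_j)-n\int f\,d\mu$ converges in law to a Gaussian variable
with variance $\ip{d^f}{(I+K)^{-1}d^f}$ and mean
$\lim_{t\downarrow0}\ip{R_td^f}{(I+K_t)^{-1}R_td^0}$.
\end{corollary}

\subsection{Overview of the argument}
The ratio of partition functions is the expectation, in the circular
ensemble, of a weight $W$ whose logarithm is quadratic in the power
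sums. A corner makes every scale between $1/n$ and $1$ contribute to
this expectation.

The \emph{Gaussian} part of the argument
(Sections~\ref{sec:model}--\ref{sec:wavelets}) treats the power sums as
independent Gaussian variables. The expectation becomes $\Theta(t)$, and
the Mellin calculus gives its asymptotics.

The \emph{particle} part (Sections~\ref{sec:local}--\ref{sec:independence})
compares this model with the gas. We first prove a local law by means of
Lagrange polynomials. We then resample the modes at scales above $L/n$,
which replaces $W$ by a weight concentrated near the corners. The
resampling must not slide the particles past a corner, so one mode per
corner has to be kept fixed. These $m$ modes are handled by Pr\"ufer
phases, which also show that different corners become independent.
Section~\ref{sec:proofs} combines the two parts.

\subsection{Relation with earlier work}
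For $\beta=2$, Johansson \cite{J22} showed that \eqref{eq:smooth}
characterizes Weil--Petersson curves. For general $\beta$, the formula
of \cite{CJ} has been extended to arcs \cite{CJV} and to external
potentials \cite{JW}, in both cases for smooth curves. For curves with
corners, Johansson and Viklund \cite{JV} found the coefficient of
$\log n$ for the planar gas in the enclosed domain at $\beta=2$. They
also found the leading order of $I^L$ and $I^F$ along equipotentials.
They conjectured that constant terms exist for that planar gas and for
$I^F$, and noted that their methods do not reach them. We use their
expansion \eqref{eq:grunsky}.

Several other ideas are borrowed. Moving particles by $O(1/n)$ goes back
to Johansson \cite{J88}; see also \cite{BFG}. The identity for Lagrange
polynomials in Section~\ref{sec:local} is a weighted form of one used by
Ameur \cite{Am}. Deducing equidistribution from bounds on a polynomial
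and on its derivative at the zeros is a theme of \cite{AB}.
Section~\ref{sec:independence} follows the method of Killip \cite{Ki}
and Killip--Stoiciu \cite{KS}.

Throughout, $C$ and $c$ are positive constants that may depend on
$\eta$, $\beta$ and $f$, but not on $n$. The exponent $c$ is small and
is decreased a bounded number of times.

\part{Discrete Mellin calculus}

\section{From the curve to a weight on the circle}\label{sec:model}

Put $G(x)=g(e^{-ix})$ for $x\in\C/2\pi\Z$ with $\Im x\ge0$. Write
$z_p=e^{-ix^*_p}$ and $\rho(x)=\min_p|x-x^*_p|$. Set
\[
 \Lambda(x,y)=\log\frac{G(x)-G(y)}{e^{-ix}-e^{-iy}},\qquad
 \Lambda_p(x,y)=\log\frac{x^{\gamma_p}-y^{\gamma_p}}{x-y}.
\]

\begin{lemma}[Continuation past the circle]\label{lem:geometry}
The map $G$ extends univalently to
$\Omega=\{\Im x>-c\rho(\Re x)\}$, and
$|G'(x)|\asymp|x-x^*_p|^{\gamma_p-1}$ near $x^*_p$. On
$\Omega\times\Omega$ the function $\Lambda$ is H\"older continuous away
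from the points $(x^*_p,x^*_p)$. Near such a point it is the sum of
$\Lambda_p(x-x^*_p,y-x^*_p)$ and a H\"older function. For bounded
imaginary parts and $i,j\ge1$,
\begin{equation}\label{eq:kernel}
 |\partial_x\Lambda|\le\frac C{\rho(x)},\qquad
 |\partial_x^i\partial_y^j\Lambda|\le\frac{C_{ij}}{\rho(x)^i\rho(y)^j}
 \left(\frac{\min(\rho(x),\rho(y))}{\max(\rho(x),\rho(y))}\right)^{c}.
\end{equation}
\end{lemma}

\begin{proof}
By Lehman's theorem \cite{Le}, $G$ continues to any finite sector at
$x^*_p$, and there
\[
 G(x^*_p+x)=\zeta^*_p+H(x^{\gamma_p}),\qquad
 H(u)=a_0u\bigl(1+O(|u|^c)\bigr),\quad a_0\ne0.
\]
Take a sector of opening slightly more than $\pi$, so that its image in
the variable $u$ has opening less than $2\pi$. Cauchy's estimate gives
$H'(u)=a_0+O(|u|^c)$. Integrating along a path of length $O(|u-v|)$
inside the sector, we get
\[
 q(u,v):=\frac{H(u)-H(v)}{u-v}=a_0+O\bigl(\max(|u|,|v|)^c\bigr).
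\]
Moreover $|\partial_uq|\le C|u|^{c-1}$. This follows from Cauchy's
estimate when $|v|\le2|u|$, and from $\partial_uq=(H'(u)-q)/(u-v)$
otherwise. Hence $q$ is H\"older continuous and nonzero near the origin.
This gives local injectivity and the decomposition of $\Lambda$.

Away from the corners $G$ extends by reflection, and compactness gives
univalence on $\Omega$ for small $c$. Finally, \eqref{eq:kernel} holds
for $\Lambda_p$ by direct differentiation, and for the H\"older part by
Cauchy's estimate after shrinking $\Omega$.
\end{proof}

Write $\zeta_j=G(x_j)$. Let $\PP$ and $\E$ refer to the circular
$\beta$-ensemble $\bx=(x_1,\dots,x_n)$, and put
\[
 \nu=\sum_j\delta_{x_j}-n\frac{dx}{2\pi},\qquad
 p_k=\int e^{ikx}d\nu,\qquad \xi_k=\sqrt{\beta/k}\;p_k.
\]
Since $\Lambda$ has mean zero in each variable and
$\Lambda(x,x)=\log g'(e^{-ix})$,
\begin{equation}\label{eq:W}
 \frac{Z_n(\eta,f)}{Z_n(\T)}\,e^{-n\int f\,d\mu}=\E W,
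\end{equation}
where
\begin{align*}
 \log W&=\frac\beta2\iint\Re\Lambda\,d\nu\,d\nu
 +\int\Bigl(\Bigl(1-\frac\beta2\Bigr)\log|G'|+f\circ G\Bigr)d\nu\\
 &=-\tfrac12\ip\xi{K\xi}+\ip d\xi .
\end{align*}
The last expression is understood as the limit of its value at $R_t\xi$
as $t\downarrow0$. We write $W(\xi)$ when we wish to display the
argument. The law of the gas is $\PP_\eta=W\PP/\E W$. Rotation
invariance gives $\E\log W=0$, so $\E W\ge1$.

Put $v_p=(\bar z_p^{\,k}k^{-1/2})_k$ and $u_p=iv_p$. Consider the
functions
\[
 f\circ G\qquad\text{and}\qquad
 \log|G'|-\sum_p(\gamma_p-1)\log|1-z_pe^{ix}|.
\]
By Lemma~\ref{lem:geometry} they are continuous, and their $j$-th
derivatives are $O(\rho^{c-j})$ for $j\ge1$. Their Fourier coefficients
are therefore $O(k^{-1-c})$, and
\begin{equation}\label{eq:dasym}
 d=\frac Q{\sqrt2}\sum_p(\gamma_p-1)v_p+\bigl(O(k^{-1/2-c})\bigr)_k .
\end{equation}

We also need a \emph{reference weight}, in which the scales above
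$L^2/n$ are removed. For $L\ge2$ put
\[
 S=I-R_{L^2/n},\qquad K'=SKS,\qquad d'=Sd^0 .
\]
A prime on $W$, $\Theta$, or a similar quantity defined later means that
$(K,d)$ is replaced by $(K',d')$. Note that $\|K'\|\le\kappa_0$.

\section{The lattice estimate and the Gaussian model}\label{sec:mellin}

Let $w_1,\dots,w_N$ be real $C^1$ functions on $(0,\infty)$. We use the
same letters for the diagonal matrices with entries $w_i(tk)$. Let
\[
 v=\sum_pa_pv_p+O(k^{-1/2-c}),\qquad
 \tilde v=\sum_p\tilde a_pv_p+O(k^{-1/2-c}),
\]
with $\tilde a_p$ real. We consider \emph{cycles}, for $N$ even, and
\emph{chains}:
\[
 \mathcal C_N=\tr\bigl(w_1Bw_2\bar B\cdots w_{N-1}Bw_N\bar B\bigr),\qquad
 \mathcal L_N=\ip v{w_1Kw_2\cdots Kw_N\tilde v}.
\]
Their continuous counterparts are
\[
 \mathcal I^p_{N,M}=\int_{(0,\infty)^N}
 \prod_{i=1}^Mh_p\Bigl(\log\frac{s_{i+1}}{s_i}\Bigr)
 \prod_{i=1}^Nw_i(s_i)\frac{ds_i}{s_i},\qquad s_{N+1}=s_1 .
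\]

\begin{lemma}[Lattice estimate for long products]\label{lem:lattice}
Suppose that $|w_i(s)|+s|w_i'(s)|\le C$ for all $i$, and that for one
index $i_0$ this quantity is at most $C\min(s,1/s)^c$. Then, for
$0<t\le1/2$,
\[
 \mathcal C_N=\sum_p\mathcal I^p_{N,N}+O(C^Nt^c),\qquad
 \mathcal L_N=\sum_p(\Re a_p)\,\tilde a_p\,\mathcal I^p_{N,N-1}+O(C^Nt^c).
\]
\end{lemma}

\begin{proof}
Insert \eqref{eq:grunsky} and the expansions of $v$ and $\tilde v$. This
produces at most $C^N$ sums over $(k_1,\dots,k_N)$. Each summand is
bounded by $C^N\mathcal M(k)$, where
\[
 \mathcal M(s)=\min\Bigl(ts_{i_0},\frac1{ts_{i_0}}\Bigr)^c\;
 \prod_{i<N}\Bigl(\frac{\min(s_i,s_{i+1})}{\max(s_i,s_{i+1})}\Bigr)^c\;
 \prod_{i\le N}\frac1{s_i}.
\]
For every $i$, writing $s_i^{-c/2}$ as $t^{c/2}(ts_{i_0})^{-c/2}$ times
a product of powers of consecutive ratios gives
\begin{equation}\label{eq:majorant}
 \int\mathcal M(s)\min(1,1/s_i)^{c}\,ds\le C^Nt^{c/2}.
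\end{equation}
The same bound holds if some of the integrals are replaced by sums over
the positive integers. A sum that contains a remainder term has an extra
factor $k_i^{-c}$, so it is controlled by \eqref{eq:majorant}.

In each remaining sum, every matrix and every end vector carries a
corner. The summand is $F(k)\prod_i\omega_i^{k_i}$, where $\omega_i$ is
the quotient of the two points $z_p$ adjacent to the index $k_i$. The
function $F$ satisfies $|F|+|s_i\partial_iF|\le C^N\mathcal M$. In one
variable, the Euler--Stieltjes estimate used in \cite{BS} and Abel
summation give
\begin{gather*}
 \Bigl|\sum_{k\ge1}F(k)-\int_0^\infty F\Bigr|
 \le\int_0^1|F|+\int_1^\infty|F'|,\\
 \Bigl|\sum_{k\ge1}\omega^kF(k)\Bigr|\le C_\omega\int_1^\infty|F'|
 \qquad(|\omega|=1,\ \omega\ne1).
\end{gather*}
If some $\omega_i\ne1$, we apply the second inequality in $k_i$.
Otherwise all the corners coincide, and we apply the first inequality in
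each variable in turn. Every error is bounded by \eqref{eq:majorant}.
The remaining integral is independent of $t$ by scaling.
\end{proof}

\begin{proposition}[Gaussian asymptotics]\label{prop:gauss}
\leavevmode
\begin{enumerate}[label=(\roman*)]
\item $\log\Theta(t)+\kappa\log t$ has a finite limit as $t\downarrow0$.
\item $\ip{R_tu_p}{(I+K_t)^{-1}d_t}=O(1)$ as $t\downarrow0$.
\item For fixed $L$, $\Theta'(1/n)\to\prod_p\vartheta_L(\alpha_p)$, where
$\vartheta_L(\alpha)>0$ depends only on $L$, $\alpha$ and $\beta$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $B_t=R_tBR_t$. Since $\det(I+K_t)=\det(I-B_t\bar B_t)$,
\begin{equation}\label{eq:series}
 \log\Theta(t)=\sum_{N\text{ even}}\frac{\mathcal C_N}N
 +\frac12\sum_{N\ge1}(-1)^{N-1}\mathcal L_N,
\end{equation}
with $v=\tilde v=d$ and all $w_i(s)=e^{-2s}$.

Apply $-t\partial_t$. Each term becomes a sum of $N$ terms in which one
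weight is replaced by $2se^{-2s}$, so Lemma~\ref{lem:lattice} applies.
In the resulting integral the weights contribute
$2(\sum s_i)e^{-2\sum s_i}$. This integrates to $1$ along every orbit of
the dilation group. Hence, up to errors $O(C^Nt^c)$,
\[
 -t\partial_t\mathcal C_N=\sum_p\frac1{2\pi}\int_\R\widehat h_p^{\,N},
 \qquad
 -t\partial_t\mathcal L_N=\frac{Q^2}2\sum_p(\gamma_p-1)^2\,
 \widehat h_p(0)^{N-1}.
\]
On the other hand, $\|B_t\|_{\mathcal S_2}^2+\|d_t\|^2\le C\log(1/t)$,
and the same bound holds after applying $t\partial_t$. So both
derivatives are $O(N\kappa_0^N\log(1/t))$.

Use the lattice estimate for $N\le\delta\log(1/t)$, with $\delta$ small,
and the last bound for larger $N$. Since
$|\widehat h_p|\le|\gamma_p-1|<1$ and $\widehat h_p(0)=\gamma_p-1$, we
obtain
\[
 -t\partial_t\log\Theta(t)
 =\sum_p\Bigl(-\frac1{4\pi}\int_\R\log(1-\widehat h_p^{\,2})
 +\frac{Q^2}4\frac{(\gamma_p-1)^2}{\gamma_p}\Bigr)+O(t^c).
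\]
By \eqref{eq:symbol},
\[
 1-\widehat h_p(\gamma_ps)^2
 =\frac{\sinh(\pi\alpha_ps)\sinh(\pi\gamma_ps)}{\sinh^2\pi s}.
\]
Using $\int_0^\infty\log(1-e^{-2\pi as})\,ds=-\pi/(12a)$, we find that
the first term in the bracket is $(1-\alpha_p)^2/(12\alpha_p)$. The sum
over $p$ is therefore $\kappa$. Integration in $t$ proves (i).

For (ii), repeat the argument with $v=u_p$ and $\tilde v=d$. The main
terms vanish because the coefficient of $v_p$ in $u_p$ is purely
imaginary.

For (iii), use \eqref{eq:series} with $t=1/n$, $v=\tilde v=d^0$ and
$w_i(s)=e^{-2s}(1-e^{-L^2s})^2$. Lemma~\ref{lem:lattice} applies to each
term, and the terms are $O_L(\kappa_0^N)$. Dominated convergence
finishes the proof.
\end{proof}

\section{Multiscale coordinates}\label{sec:wavelets}

To work with one scale at a time we use wavelets. Identify $h\in\HH$
with the function $\sqrt2\,\Re\sum h_ke^{-ikx}$. Let $(e_I)$ be the
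periodic Meyer basis \cite{Me}, indexed by the dyadic arcs $I$. Put
\[
 \ell_I=n|I|,\qquad \br I=1+\frac{\min_I\rho}{|I|},\qquad
 \lg\ell=\log(e+\ell).
\]
Sums over $\ell$ run over the possible values of $\ell_I$.

A \emph{bump on $I$} is a function with frequencies $|k|\asymp1/|I|$
whose $j$-th derivative is
$O_{j,N}\bigl(|I|^{-j}(1+\dist(x,I)/|I|)^{-N}\bigr)$ for all $j$ and
$N$. We have $\xi_I:=\ip\xi{e_I}=\nu(f_I)$ for a bump $f_I$. For a
finitely supported sequence $h$, put
\[
 \psi_h(x)=2\Re\sum_k\frac{i\,h_k}{\sqrt{\beta k}}\,e^{-ikx},\qquad
 d\mu_h=\psi_h'\,\frac{dx}{2\pi}.
\]
Adding $\mu_h$ to $\nu$ adds $h$ to $\xi$. The function $\psi_{e_I}$ is
a bump on $I$, and
\begin{equation}\label{eq:psi-corner}
 \psi_h(x^*_p)=-2\beta^{-1/2}\ip h{u_p}.
\end{equation}

\begin{definition}[Profiles]
A vector $v$, or a matrix $M$, has \emph{profile} $F$ if for every $N$
\[
 |v_I|\le C_N\frac{F(\ell_I)}{\br I^{N}},\qquad\text{or}\qquad
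 |M_{IJ}|\le C_N\frac{F(\ell_I)}{\br I^N\br J^N}
 \Bigl(\frac{\min(|I|,|J|)}{\max(|I|,|J|)}\Bigr)^c.
\]
\end{definition}

Our profiles are built from powers of $\lg$ and from small powers of
$\min(1,\ell/\ell_0)$ and $\min(1,\ell_0/\ell)$. After decreasing $c$,
it does not matter whether $F$ is evaluated at $\ell_I$ or at $\ell_J$.
Summing geometric series shows that profiles multiply under matrix
products. It also shows that traces and inner products are bounded by
$C\sum_\ell F(\ell)$, where $F$ is the product of the profiles involved.

\begin{lemma}[Basic profiles]\label{lem:profiles}
\leavevmode
\begin{enumerate}[label=(\roman*)]
\item $K$, $d$ and $u_p$ have profile $1$, and $d^f$ has profile
$(\ell/n)^c$. Multiplying any of them by $R_t$ improves the profile by
the factor $\min(1,\ell/nt)^c$. Multiplying by $I-R_t$ improves it by
$\min(1,nt/\ell)^c$. These operations may be iterated.
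\item If $M$ has profile $1$ and $\|M\|\le\kappa_0$, then $(I+M)^{-1}-I$
has profile $1$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $K_{IJ}=-\beta\iint\Re\Lambda\,d\mu_{e_I}d\mu_{e_J}$. Shift the
arguments of $\Lambda$ by $i|I|$ and $i|J|$, which replaces the two
bumps by other bumps. Integrate by parts $N$ times in each variable, and
apply \eqref{eq:kernel} with $\rho(x+i|I|)\asymp\rho(x)+|I|$. This gives
the profile of $K$.

The coordinates of $u_p$ and $v_p$ are values of bumps at $x^*_p$. For a
continuous function with $j$-th derivative $O(\rho^{c-j})$, integration
by parts outside the $|I|$-neighbourhood of the corners gives the
profile $|I|^c$. This covers $d$ and $d^f$. The multipliers $R_t$ and
$I-R_t$ send a bump on $I$ to $\min(1,|I|/t)$, respectively
$\min(1,t/|I|)$, times a bump. This proves (i).

For (ii) we use a standard conjugation argument; compare \cite{Ja}. Let
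$De_I=|I|e_I$. The Schur test gives
$\|D^\eps MD^{-\eps}-M\|\le C|\eps|$ for small $\eps$. Hence
$D^{\eps}(I+M)^{-1}D^{-\eps}$ is bounded for small $\eps$ of either
sign. Now use $(I+M)^{-1}-I=-M+M(I+M)^{-1}M$.
\end{proof}

\part{The particle system}

\section{The local law}\label{sec:local}

Let $r$ run over the numbers $2^i/n\le\pi$, $i\in\Z$. Let $[\nu]_r$ be
the supremum of $|\nu(\phi)|$ over all $\phi$ that are supported in one
component of $\{r<\rho<4r\}$ and satisfy $|\phi^{(j)}|\le r^{-j}$ for
$j\le2$. Fix a smooth partition of unity $(\chi_r)$ subordinate to these
sets. Near the corners we take it to consist of dilates of one fixed
function.

\begin{proposition}[Local law]\label{prop:local}
Uniformly in $r$, in $0<\eps<1$ and in large $n$,
\[
 \E_\eta[\nu]_r\le C\lg(nr),\qquad
 \PP_\eta\bigl(\min_j\rho(x_j)\le\eps/n\bigr)\le C\eps^c.
\]
The same bounds hold under $\PP$.
\end{proposition}

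\begin{proof}
The proof applies to the circle with $m$ marked points, on taking
$\gamma_p=1$. So it suffices to treat $\PP_\eta$.

\emph{Step 1: a polynomial inequality.}
Let $\mathsf g(\zeta)=\int\log|\zeta-\zeta'|\,d\mu(\zeta')$. This is the
Green function outside $\eta$ and zero inside. For $\zeta=G(x)\in\eta$,
put $\delta(\zeta)=n^{-1}(\rho(x)+1/n)^{\gamma_p-1}$, where $x^*_p$ is a
nearest corner. Fix $\zeta_0\in\eta$, and put $\delta_0=\delta(\zeta_0)$
and $w(\zeta)=1+|\zeta-\zeta_0|/\delta_0$. By Lemma~\ref{lem:geometry}
there is $A>0$ such that, for $\zeta\in\eta$,
\begin{equation}\label{eq:delta}
 n\mathsf g\le C\ \text{ on }B(\zeta,10\delta(\zeta)),\qquad
 \delta(\zeta)\ge c\,\delta_0\,w(\zeta)^{-A}.
\end{equation}
We claim that every polynomial $P$ of degree less than $n$ satisfies
\begin{equation}\label{eq:nikolskii}
 |P|^\beta\le Cw^{2A+2}e^{\beta n\mathsf g}\,\|P\|^\beta\ \text{ on }\C,
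 \qquad
 \|P\|^\beta:=\frac1{\delta_0}\int_\eta\frac{|P|^\beta}{w^{A+2}}\,|d\zeta|.
\end{equation}

Let $U_0$ be a component of $\C\setminus\eta$. Since $\eta$ has no
cusps, the other component contains a point $\zeta'$ with
$|\zeta-\zeta'|\asymp\delta_0w(\zeta)$ on $\overline{U_0}$. The function
$|P|^\beta e^{-\beta n\mathsf g}|\zeta-\zeta'|^{-A-2}$ has a subharmonic
logarithm in $U_0$. It is therefore dominated by the modulus of a
bounded holomorphic function with the same boundary modulus. In the
exterior this function can be chosen to vanish at infinity. Cauchy's
formula gives
\[
 |P(\zeta)|^\beta\le Cw(\zeta)^{A+2}e^{\beta n\mathsf g(\zeta)}
 \frac{\delta_0}{\dist(\zeta,\eta)}\|P\|^\beta .
\]
For $\zeta\in\eta$, average the logarithm of this inequality over the
disc of radius $\min(\delta(\zeta),\delta_0)$ about $\zeta$, and use
\eqref{eq:delta}. This proves \eqref{eq:nikolskii} on $\eta$. The
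maximum principle, with the same auxiliary points, extends it to $\C$.

\emph{Step 2: Lagrange polynomials.}
Put $P(\zeta)=\prod_j(\zeta-\zeta_j)$, $P_j=P/(\zeta-\zeta_j)$ and
$\mathsf L_j=P_j/P_j(\zeta_j)$. Define $X\ge0$ by
\[
 e^{\beta X}=1+\sum_jw(\zeta_j)^{-A-2}\|\mathsf L_j\|^\beta .
\]
With $A_1=(2A+2)/\beta$, inequality \eqref{eq:nikolskii} gives
\begin{equation}\label{eq:lagrange}
 |\mathsf L_j(\zeta)|\le
 Ce^{X}w(\zeta)^{A_1}w(\zeta_j)^{A_1}e^{n\mathsf g(\zeta)}.
\end{equation}

Given the other particles, $\zeta_j$ has density proportional to
$|P_j|^\beta e^f$. For the conditional expectation $\E_j$ we therefore
have
\[
 \E_j\Bigl[w(\zeta_j)^{-A-2}\int_\eta|\mathsf L_j|^\beta w^{-A-2}e^f\Bigr]
 =\E_j\bigl[w(\zeta_j)^{-A-2}\bigr]\int_\eta w^{-A-2}e^f .
\]
Let $N_0\le n$ be the supremum over $\zeta\in\eta$ of the expected number
of particles in $B(\zeta,\delta(\zeta))$. By \eqref{eq:delta}, the set
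$\eta\cap\{w\le s\}$ is covered by $Cs^{A+1}$ such discs. Hence
\[
 \E_\eta e^{\beta X}\le1+C\,\E_\eta\sum_jw(\zeta_j)^{-A-2}\le1+CN_0.
\]

Suppose that $\zeta_j\in B(\zeta_0,\delta_0)$. Apply Jensen's formula to
$\mathsf L_j$ on $B(\zeta_j,6\delta_0)$. By \eqref{eq:lagrange}, the
disc $B(\zeta_0,\delta_0)$ contains at most $C(1+X)$ particles. Thus
$N_0\le C+C\log(1+CN_0)$, which gives
\[
 N_0\le C,\qquad \E_\eta X\le C.
\]
This proves the first assertion for $nr\le1$.

By \eqref{eq:nikolskii}, the conditional density of $\zeta_j$ on
$\eta\cap B(\zeta_0,\delta_0)$ is at most
$C\delta_0^{-1}\E_j[w(\zeta_j)^{-A-2}]$. Summing over $j$, the intensity
of the gas there is at most $C/\delta_0$. Taking $\zeta_0=\zeta^*_p$
proves the second assertion.

\emph{Step 3: the potential.}
Take $\zeta_0=\zeta^*_p$. Put
\[
 U=\log|P|-n\mathsf g,\qquad A_2=3A_1+A+1,\qquad
 U_*=\sup_\C\,(U-A_2\log w).
\]
By \eqref{eq:lagrange} and Cauchy's estimate, $|\mathsf L_j-1|\le1/2$ on
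$B(\zeta_j,2r_j)$, where
$r_j=c\,\delta_0e^{-X}w(\zeta_j)^{-2A_1-A}$. In particular the discs
$B(\zeta_j,r_j)$ are disjoint.

Use the identity $|P|=|\mathsf L_j|\,|\zeta-\zeta_j|\,|P'(\zeta_j)|$
twice. Together with \eqref{eq:lagrange}, it gives
\[
 U_*\le C+X+(A_1+1)\log w(\zeta_j)+\log\bigl(\delta_0|P'(\zeta_j)|\bigr).
\]
On the circle $|\zeta-\zeta_j|=r_j$ it then gives
\[
 U\ge U_*-C-2X-A_2\log w .
\]

Let $J$ be an arc of $\eta$ starting at $\zeta^*_p$ with $n\mu(J)=A_2$.
Put
\[
 \Xi(\zeta)=n\int_J\log\frac{|\zeta-\zeta'|}{\delta_0}\,d\mu(\zeta'),
 \qquad
 \widetilde U=U+\sum_j\log^+\frac{r_j}{|\zeta-\zeta_j|}.
\]
The arc $J$ lies in $B(\zeta^*_p,C\delta_0)$. The measure $n\mu|_J$
gives mass $O(s^{1/2})$ to any disc of radius $s\delta_0$. Hence
$\Xi=A_2\log w+O(1)$.

The function $\widetilde U+\Xi$ is continuous, is superharmonic off the
circles, and tends to $+\infty$ at infinity. By the minimum principle it
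is at least $U_*-C-2X$ everywhere. Also $U\le U_*+A_2\log w$, and
$\widetilde U-U$ is supported in disjoint discs of radius at most
$\delta_0$. It follows that, for $s\ge1$,
\begin{equation}\label{eq:L1}
 \frac1{(s\delta_0)^2}\int_{B(\zeta^*_p,s\delta_0)}|U-U_*|\,dA
 \le C(1+X+\log s).
\end{equation}

Now let $nr\ge1$, and let $\phi$ be a test function for $[\nu]_r$ whose
support is within distance $Cr$ of $x^*_p$. Extend it to
$\tilde\phi(x+iy)=\phi(x)\chi(y/r)$, with a cutoff $\chi$ chosen so that
the support lies in $\Omega$. There $\Delta(U\circ G)=2\pi\nu$. Hence
\[
 |\nu(\phi)|\le Cr^{-2}\int_{\operatorname{supp}\tilde\phi}|U\circ G-U_*|\,dA.
\]
On this support $|G'|\asymp r^{\gamma_p-1}$. So \eqref{eq:L1}, with
$s=C(nr)^{\gamma_p}$, gives $|\nu(\phi)|\le C(X+\lg(nr))$. Take the
supremum over $\phi$, and then the expectation.
\end{proof}

The $m$ modes that cannot be resampled are the \emph{phases}
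\[
 Y_p=\ip\xi{R_{1/n}u_p},\qquad y=(Y_1,\dots,Y_m)/\sqrt{\log n}.
\]

\begin{definition}[Good configurations]
For $a\ge3$, let $\GG_a^0$ be the set of configurations with no particle
at a corner and with
\[
 [\nu]_r\le a\min(1,nr)\lg(nr)^a\qquad\text{for all }r.
\]
Put $\GG_a=\GG_a^0\cap\{\max_p|Y_p|\le a\log n\}$.
\end{definition}

From now on, constants may also depend on $a$. Decomposing $f_I$ with
the partition $(\chi_r)$ gives
\begin{equation}\label{eq:xi}
 |\xi_I|\le C\min(1,\ell_I)\lg(\ell_I)^{a+1}\br I^4\qquad\text{on }\GG_a^0.
\end{equation}
The same bound holds for $R_t\xi$. On $\GG_a^0$ the formula
$\log W=-\frac12\ip\xi{K\xi}+\ip d\xi$ therefore holds as an absolutely
convergent series in wavelet coordinates.

Put $t_n=(\log n)^2/n$. By \eqref{eq:xi} and Lemma~\ref{lem:profiles},
on $\GG_a^0$ we have
\begin{equation}\label{eq:smoothing}
 |\log W(\xi)-\log W(R_{t_n}\xi)|+|Y_p-\ip\xi{R_{t_n}u_p}|
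 \le C(\log\log n)^C .
\end{equation}

To control the phases we need one exact inequality.

\begin{lemma}[Gaussian domination]\label{lem:jack}
Let $M$ be $K$ or $0$, and let $v$ be a bounded sequence. For $n$ large,
depending only on $\beta$, and $t=t_n$,
\[
 \E\exp\bigl(-\tfrac12\ip{R_t\xi}{MR_t\xi}+\ip v{R_t\xi}\bigr)
 \le\Theta[R_{t/2}MR_{t/2},R_{t/2}v].
\]
\end{lemma}

\begin{proof}
Put $\varsigma=2/\beta$, and give $p_k$ the degree $k$. The Jack
polynomials $J_\lambda$ with parameter $\varsigma$ form a homogeneous
basis of the polynomials in $p_1,p_2,\dots$. They are orthogonal under
$\PP$. They are also orthogonal when the $p_k$ are independent complex
Gaussian variables with $\E|p_k|^2=\varsigma k$. The ratio of the first
squared norm to the second is
\[
 \mathcal N_\lambda=\prod_{(i,j)\in\lambda}
 \frac{n-i+1+(j-1)\varsigma}{n-i+j\varsigma}
\]
if $\lambda$ has at most $n$ rows, and is zero otherwise. See
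\cite[Chapter~VI, \S10]{Mac} and \cite{JM}.

If $\varsigma\ge1$, then $\mathcal N_\lambda\le1$. If $\varsigma<1$, each
factor is at most $(n-i+1)/(n-i+\varsigma)$. These numbers increase with
$i$, and their product over $i\le n$ is at most $n/\varsigma$. A column
of length $s$ therefore contributes at most $(n/\varsigma)^{s/n}$. In
both cases $\mathcal N_\lambda\le e^{t|\lambda|}$.

The integrand is $|F|^2$, where $F$ is the exponential of a holomorphic
quadratic expression in the $p_k$. Multiplying the part of $F$ of degree
$q$ by $e^{tq/2}$ replaces $t$ by $t/2$. The Gaussian expectation of the
resulting $|F|^2$ is the right side of the assertion.
\end{proof}

\begin{proposition}[Tightness]\label{prop:tight}
We have $\lim_{a\to\infty}\liminf_{n\to\infty}\PP_\eta(\GG_a)=1$, and
the same holds under $\PP$.
\end{proposition}

\begin{proof}
If there is no particle in $\{\rho<4r\}$, then $[\nu]_r\le nr$. So
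Proposition~\ref{prop:local} and Markov's inequality give the assertion
for $\GG_a^0$.

Apply Lemma~\ref{lem:jack} with $M=K$ and $v=d\pm u_p$. Its right side
is at most $n^{C}$, with $C$ independent of $a$. By \eqref{eq:smoothing}
and $\E W\ge1$,
\[
 \PP_\eta\bigl(\GG_a^0,\ |Y_p|>a\log n\bigr)\le n^{C-a+o(1)}.
\]
For $\PP$, take $M=0$ and $v=\pm u_p$.
\end{proof}

\section{Resampling the large scales}\label{sec:resampling}

In this section $a$ is fixed, $L$ is large, and $n$ is large in terms of
$a$ and $L$. We write $o_L(1)$ for a quantity that tends to zero as
$L\to\infty$, uniformly in such $n$ and in the configuration. Constants
depend on $L$ only when this is shown by a subscript.

Let $V$ be the span of the $e_I$ with $\ell_I\ge L$ and
$\br I\le\lg\ell_I$. Let $\Pi$ be the orthogonal projection onto $V$.
Put
\begin{gather*}
 V_0=\{h\in V:\ip h{u_p}=0\text{ for all }p\},\\
 \HH_b=\{h\in V_0:|h_I|\le b\lg(\ell_I)^b\text{ for all }I\}.
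\end{gather*}
Define
\[
 \Gamma(\xi)=\int_{V_0}\exp\Bigl(\ip h{d-(I+K)\xi}
 -\tfrac12\ip h{(I+K)h}\Bigr)\,dh .
\]
The integrand equals $\Gamma(\xi)/\Gamma(\xi+h)$. Hence
\begin{equation}\label{eq:density}
 h\longmapsto1/\Gamma(\xi+h)\quad
 \text{is a Gaussian probability density on }V_0.
\end{equation}
It is the law of the increment when the $V_0$-component of $\xi$ is
resampled in the Gaussian model. Let $\varphi_\Sigma$ denote the centred
Gaussian density on $\R^m$ with covariance $\Sigma$.

\begin{lemma}[Gaussian fibres]\label{lem:fibres}
There is $b=b(a)$ such that the following hold on $\GG_a$.
\begin{enumerate}[label=(\roman*)]
\item The density \eqref{eq:density} has its mean in $\HH_b$ and gives
$\HH_b$ mass $1-o_L(1)$. The same is true for $\Gamma'$.
\item There is a matrix $\Sigma_n$, independent of the configuration,
with $cI\le\Sigma_n\le CI$ and
\[
 \frac{W\Gamma}{W'\Gamma'}(\xi)=\frac{\Theta(1/n)}{\Theta'(1/n)}\,
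 \frac{\varphi_{\Sigma_n}(y)}{\varphi_I(y)}\,
 \exp\Bigl(o_L(1)+O_L\Bigl(\frac{1+|y|}{\sqrt{\log n}}\Bigr)\Bigr).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\xi_\perp=\xi-\Pi\xi$, $M=\Pi K\Pi$ and $v=\Pi(d-K\xi_\perp)$. Put
also
\begin{gather*}
 \Sigma_{pq}=\ip{\Pi u_p}{(I+M)^{-1}\Pi u_q},\\
 \widetilde Y_p=\ip{\Pi u_p}{\xi}-\ip{\Pi u_p}{(I+M)^{-1}v}.
\end{gather*}
Integrate over $V$ and then condition on the $m$ linear constraints.
This gives
\begin{equation}\label{eq:fibre}
 W(\xi)\Gamma(\xi)=\mathcal J(\xi)\,W(\xi_\perp)\,\Theta[M,v]\,
 \varphi_\Sigma(\widetilde Y),
\end{equation}
where $\mathcal J(\xi)$ does not depend on $(K,d)$. The mean of
\eqref{eq:density} is
\begin{equation}\label{eq:mean}
 (I+M)^{-1}v-\Pi\xi+\sum_p(\Sigma^{-1}\widetilde Y)_p\,(I+M)^{-1}\Pi u_p.
\end{equation}

We use two profiles,
\[
 F_1(\ell)=\min(1,\ell/L^2)^c,\qquad
 F_2(\ell)=\min(1,L/\ell)^c+\lg(L+\ell)^{-N},
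\]
where $N$ may be taken as large as we wish. Let $t=1/n$. By
Lemma~\ref{lem:profiles}, $K-K'$ and $d-d'$ have profile $F_1$.

If $e_I\notin V$, then either $\ell_I<L$ or $\br I>\lg\ell_I$. Hence
$M-K_t$, $\Pi d-d_t$ and $\Pi u_p-R_tu_p$ have profile $F_2$. For the
same reason, by \eqref{eq:xi},
\[
 |(\xi_\perp)_I|\le C_N\lg(L)^CF_2(\ell_I)\br I^{C_N},
\]
where the exponent of $\lg L$ depends only on $a$. So $v-d_t$ has
profile $\lg(L)^CF_2$. The same statements hold with primes.

The vectors $\Pi u_p$ and $R_tu_p$ have profile $\min(1,\ell)^c$, and
$\sum_\ell\min(1,\ell)^cF_2(\ell)=O_L(1)$. The resolvent identity and
Proposition~\ref{prop:gauss}(ii) therefore give
$\widetilde Y=Y+O_L(1)$. Likewise
\[
 \ip{\Pi u_p}{\Pi u_q}=\delta_{pq}\log n+O_L(1),
\]
so that $\Sigma_n:=\Sigma/\log n$ satisfies $cI\le\Sigma_n\le CI$. Since
$K'$ and $d'$ have profile $\min(1,L^2/\ell)^c$, we also get
$\widetilde Y'=Y+O_L(1)$ and $\Sigma'=(\log n)I+O_L(1)$.

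On $\GG_a$ it follows that $|\Sigma^{-1}\widetilde Y|\le C$. By
\eqref{eq:xi} and Lemma~\ref{lem:profiles}, the coordinates of
\eqref{eq:mean} are then at most $C\lg(\ell_I)^C$. Each coordinate has
variance at most $(1-\kappa_0)^{-1}$, and $V$ contains $O(\lg\ell)$
basis vectors at scale $\ell$. A union bound proves (i).

For (ii), note that for $N$ large
\begin{equation}\label{eq:overlap}
 \lg(L)^C\sum_\ell\sqrt{F_1(\ell)F_2(\ell)}=o_L(1).
\end{equation}
In particular $W(\xi_\perp)/W'(\xi_\perp)=e^{o_L(1)}$.

Let $(M_{s\sigma},v_{s\sigma})$, $0\le s,\sigma\le1$, be the bilinear
interpolation of the four pairs
\[
 (K'_t,d'_t),\qquad(K_t,d_t),\qquad(M',v'),\qquad(M,v).
\]
Here $s$ removes the prime, and $\sigma$ passes from the first two pairs
to the last two. All these operators have norm at most $\kappa_0$ and
profile $1$. Up to a factor $\lg(L)^C$, the vectors have profile $1$,
the $s$-derivatives have profile $F_1$, and the $\sigma$-derivatives
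have profile $F_2$. The mixed derivatives have both profiles, and hence
profile $\sqrt{F_1F_2}$.

Now $\partial_s\partial_\sigma\log\Theta[M_{s\sigma},v_{s\sigma}]$ is a
finite sum of traces and inner products. Each contains either a mixed
derivative or one derivative of each kind. By
Lemma~\ref{lem:profiles}(ii) and \eqref{eq:overlap}, it is $o_L(1)$.
Therefore
\[
 \frac{\Theta[M,v]}{\Theta[M',v']}
 =\frac{\Theta(1/n)}{\Theta'(1/n)}\,e^{o_L(1)}.
\]
Insert these estimates in \eqref{eq:fibre}, and use
$|y|\le C\sqrt{\log n}$.
\end{proof}

We now realize the shift $\xi\mapsto\xi+h$ by moving the particles. For
$h\in\HH_b$, let $T_h$ be the inverse of the map
$x\mapsto x+\psi_h(x)/n$. By \eqref{eq:psi-corner} it fixes the corners.
Let $\pi(\bx)$ be the density of the measure $W\PP$.

\begin{lemma}[Transport]\label{lem:transport}
Given $a$ and $b$, there is $a'$ with the following property. Let
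$\bx\in\GG_a$ and $h\in\HH_b$. Then $T_h$ is a diffeomorphism of the
circle, and $\tilde\bx=(T_hx_j)_j$ belongs to $\GG_{a'}$. If $\tilde\xi$
is the vector associated with $\tilde\bx$, then
\begin{gather}
 \pi(\tilde\bx)\,\Gamma(\tilde\xi)\prod_jT_h'(x_j)
 =\pi(\bx)\,\Gamma(\xi)\,e^{o_L(1)},\label{eq:invariance}\\
 \Gamma(\tilde\xi)=\Gamma(\xi+h)e^{o_L(1)},\qquad
 \Gamma(\tilde\xi-h)=\Gamma(\xi)e^{o_L(1)}.\label{eq:stability}
\end{gather}
The relations \eqref{eq:stability} also hold for $\Gamma'$.
\end{lemma}

\begin{proof}
Write $T=T_h$. Summing the bumps gives, for $1\le j\le5$,
\begin{equation}\label{eq:psi}
 |\psi_h^{(j)}|\le C(\rho+L/n)^{-j}\lg(L+n\rho)^C .
\end{equation}
Put $\sigma_r=(L+nr)^{-3/4}$. Since $\psi_h$ vanishes at the corners,
$T$ is a diffeomorphism for large $L$, and
\begin{equation}\label{eq:T}
 |(T-\mathrm{id})^{(j)}|\le C\sigma_\rho\,\rho^{1-j},\qquad0\le j\le5.
\end{equation}

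The image of $n\,dx/2\pi$ under $T$ is $n\,dx/2\pi+\mu_h$. Hence
$\tilde\nu=T_*\nu+\mu_h$. By \eqref{eq:psi} and \eqref{eq:T},
$\tilde\bx\in\GG^0_{a'}$ for some $a'$ that does not depend on $L$ or
$n$.

Write $\tilde\xi=\xi+h+\eps$, so that $\eps_I=\nu(f_I\circ T-f_I)$. For
$j\le2$,
\[
 r^j\bigl|\bigl(\chi_r(f_I\circ T-f_I)\bigr)^{(j)}\bigr|
 \le C\sigma_r\frac r{|I|}\Bigl(1+\frac r{|I|}\Bigr)^2,
\]
with additional rapid decay when $r\ge8\br I|I|$. Summing over $r$ gives
\begin{equation}\label{eq:eps}
 |\eps_I|\le C(L+\ell_I)^{-1/2}\min(1,\ell_I)\br I^5 .
\end{equation}
So $\eps$ has inner product $o_L(1)$ with every element of any fixed
$\HH_{b'}$, and with every vector of profile $\lg^C$. In particular
$W(\tilde\xi)=W(\xi+h)e^{o_L(1)}$. Moreover
$\ip h{R_{1/n}u_p}=\ip h{(R_{1/n}-I)u_p}$ is bounded. The phases thus
change by $O(1)$, and $\tilde\bx\in\GG_{a'}$ after enlarging $a'$.

The derivative of $\log\Gamma$ in the direction $\eps$ is
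$-\ip{\bar h}{(I+K)\eps}$, where $\bar h$ is the mean of
\eqref{eq:density}. This mean is an affine function of the base point.
By Lemma~\ref{lem:fibres}(i), it lies in a fixed $\HH_{b'}$ at each of
$\xi$, $\xi+h$, $\tilde\xi$ and $\tilde\xi-h$. This proves
\eqref{eq:stability}, and the same argument applies to $\Gamma'$.

It remains to transform the density of the circular ensemble. Put
\[
 \mathcal R(x,x')=\log\left|\frac{e^{iTx}-e^{iTx'}}{e^{ix}-e^{ix'}}\right|.
\]
Expand the empirical measure as $\nu+n\,dx/2\pi$. The logarithm of the
ratio of the densities at $\tilde\bx$ and $\bx$, with the Jacobian
included, is then exactly
\[
 -\ip{\xi+\eps}h-\tfrac12\|h\|^2+\frac\beta2\iint\mathcal R\,d\nu\,d\nu
 +\Bigl(1-\frac\beta2\Bigr)\sum_j\log T'(x_j).
\]

Let $\bar\rho=\max(\rho(x),\rho(x'))$. We have
\[
 |\partial_x^i\partial_{x'}^j\mathcal R|
 \le C\sigma_{\bar\rho}\,\rho(x)^{-i}\rho(x')^{-j},\qquad i,j\le2.
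\]
For $|x-x'|\le\bar\rho/2$ this follows from \eqref{eq:T} and Taylor's
formula. Otherwise it follows by direct differentiation, because
$r\sigma_r$ is increasing. Hence
\[
 \Bigl|\iint\mathcal R\,d\nu\,d\nu\Bigr|
 \le C\sum_{r,r'}\sigma_{\max(r,r')}[\nu]_r[\nu]_{r'}=o_L(1).
\]
Since $\int(T'-1)\,dx=0$, we also have
\[
 \Bigl|\sum_j\log T'(x_j)\Bigr|
 \le C\sum_r\sigma_r[\nu]_r+Cn\int\sigma_{\rho(x)}^2\,dx=o_L(1).
\]
Thus $\pi(\tilde\bx)\prod_jT'(x_j)/\pi(\bx)$ equals $e^{o_L(1)}$ times
the integrand in the definition of $\Gamma(\xi)$. That integrand is
$\Gamma(\xi)/\Gamma(\xi+h)$, so \eqref{eq:invariance} follows from
\eqref{eq:stability}.
\end{proof}

\begin{proposition}[Resampling inequality]\label{prop:resampling}
For every $a$ and every sufficiently large $a'$,
\[
 e^{-o_L(1)}\,\E[W\mathbf 1_{\GG_a}]
 \le\E\Bigl[W\frac\Gamma{\Gamma'}\mathbf 1_{\GG_{a'}}\Bigr]
 \le e^{o_L(1)}\,\E W .
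\]
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:fibres}(i),
\[
 \E[W\mathbf 1_{\GG_a}]\le e^{o_L(1)}\int_{\HH_b}\int_{\GG_a}
 \frac{\pi(\bx)\Gamma(\xi)}{\Gamma(\xi)\,\Gamma'(\xi+h)}\,d\bx\,dh.
\]
For each $h$, change variables to $\tilde\bx$. By
Lemma~\ref{lem:transport}, the right side is at most
\[
 e^{o_L(1)}\int_{\GG_{a'}}\int_{V_0}
 \frac{\pi(\tilde\bx)\Gamma(\tilde\xi)}
 {\Gamma(\tilde\xi-h)\,\Gamma'(\tilde\xi)}\,dh\,d\tilde\bx .
\]
Integration in $h$, using \eqref{eq:density}, gives the first
inequality.

For the second, take $b'=b(a')$. In the same way, up to factors
$e^{o_L(1)}$, the middle term is at most
\[
 \int_{\HH_{b'}}\int_{\GG_{a'}}
 \frac{\pi(\bx)\Gamma(\xi)}{\Gamma'(\xi)\,\Gamma(\xi+h)}\,d\bx\,dh,
\]
and this is at most
\[
 \int\!\!\int_{V_0}\frac{\pi(\tilde\bx)}{\Gamma'(\tilde\xi-h)}\,dh\,d\tilde\bx
 =\E W.\qedhere
\]
\end{proof}

\section{Independence of the corners}\label{sec:independence}

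It remains to evaluate an expectation that involves only the phases and
the microscopic neighbourhoods of the corners. We recall the following
description of the circular ensemble from \cite{KN,KS}.

Let $\omega_0,\omega_1,\dots$ be independent rotation invariant
variables, with $|\omega_j|^2$ of law $\mathrm{Beta}(1,\beta(j+1)/2)$.
The Pr\"ufer phases are the increasing functions defined by
\[
 \Psi_0(x)=x,\qquad
 \Psi_{j+1}(x)=\Psi_j(x)+x-2\Im\log\bigl(1-\omega_je^{i\Psi_j(x)}\bigr).
\]
If $\varpi$ is an independent uniform angle, the solutions of
$\Psi_{n-1}(x)\in\varpi+2\pi\Z$ have law $\PP$. After multiplication by
$n$, they converge to the process $\mathrm{Sine}_\beta$. This is the set
of solutions $u$ of $\Delta_1(u)\in\varpi+2\pi\Z$, where
\begin{equation}\label{eq:sde}
 d\Delta_s(u)=u\,ds+\frac2{\sqrt{\beta s}}
 \Im\bigl((e^{i\Delta_s(u)}-1)\,d\mathcal Z_s\bigr),\qquad\Delta_0=0,
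\end{equation}
and $\mathcal Z$ is a planar Brownian motion.

\begin{lemma}[Joint limit]\label{lem:independence}
Under $\PP$, the vector $y$ and the $m$ point processes
$\{n(x_j-x^*_p)\}_j$ converge jointly in law. The limit consists of a
standard Gaussian vector and $m$ copies of $\mathrm{Sine}_\beta$, all
independent.
\end{lemma}

\begin{proof}
Put $\omega_{j,p}=\omega_je^{i\Psi_j(x^*_p)}$. For each $p$, this
sequence has the same law as $(\omega_j)$. For $p\ne q$, the conditional
covariance of $\omega_{j,p}$ and $\omega_{j,q}$ given the past is
$e_j\E|\omega_j|^2$, where
$e_j=\exp i(\Psi_j(x^*_p)-\Psi_j(x^*_q))$. We have
\[
 |e_{j+1}-e^{i(x^*_p-x^*_q)}e_j|\le C|\omega_j|.
\]
Summation by parts therefore gives
\begin{equation}\label{eq:cross}
 \E\sup_{k}\Bigl|\sum_{j=j_0}^ke_j\,\E|\omega_j|^2\Bigr|
 \le C(1+j_0)^{-1/2}.
\end{equation}
The conditional means of $\omega_{j,p}\omega_{j,q}$ vanish. By the
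martingale central limit theorem, the vector
$(\Psi_{n-1}(x^*_p)-nx^*_p)_p/\sqrt{\log n}$ is asymptotically Gaussian
with covariance $(4/\beta)I$.

Let $D$ be the primitive of $\nu$ with mean zero. The function
$\Psi_{n-1}(x)-nx$ also has mean zero, so it differs from $2\pi D(x)$ by
a bounded amount. Moreover $\E|\Psi_j(x)-\Psi_j(x')|=(j+1)|x-x'|$.
Summing the variances of the martingale increments gives
\[
 \E|D(x)-D(x')|^2\le C+C\sum_{j\le n}\frac{\min(1,j|x-x'|)}j
 \le C\lg(n|x-x'|).
\]
Now $Y_p$ is $-\pi\sqrt\beta$ times the Poisson average of $D$ at
$x^*_p+i/n$. Hence
\[
 Y_p=-\tfrac12\sqrt\beta\,\bigl(\Psi_{n-1}(x^*_p)-nx^*_p\bigr)+O(1)
\]
in probability, and $y$ is asymptotically standard Gaussian.

Fix $\eps>0$. Up to $o(1)$ in probability, $y$ depends only on the
$\omega_j$ with $j<\eps^2n$. By \eqref{eq:cross}, the processes
\[
 s\longmapsto\sum_{\eps^2n\le j<sn}\omega_{j,p},\qquad p=1,\dots,m,
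\]
converge to independent time-changed planar Brownian motions. These are
independent of the earlier variables.

Restart the relative phase $\Psi_j(x^*_p+u/n)-\Psi_j(x^*_p)$ from zero
at time $\eps n$. The difference between the true and the restarted
solution is a martingale of constant sign. At time $n-1$ it is therefore
$O(\eps|u|)$ in $L^1$. By the stability theorem for stochastic equations
\cite{KP}, the restarted solutions converge to solutions of
\eqref{eq:sde} on $[\eps,1]$. For different $p$ they are driven by
independent Brownian motions.

Finally, $\Psi_{n-1}(x^*_p)$ contains the increment made between times
$\eps^2n$ and $\eps n$. After centring, these $m$ increments converge to
independent Gaussian variables of variance $(4/\beta)\log(1/\eps)$.
They are asymptotically independent of the earlier variables and of the
later rotated variables $\omega_{j,p}$.

Let $n\to\infty$ and then $\eps\to0$. The angles
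$\varpi-\Psi_{n-1}(x^*_p)$ become uniform modulo $2\pi$. They become
independent of one another, of $y$, and of the relative phases. The
angles and the relative phases determine the point counts in intervals,
and the lemma follows.
\end{proof}

\begin{proposition}[The reference expectation]\label{prop:reference}
Let $a$ be large and outside a countable set that depends only on
$\beta$. Fix $L$, and let $cI\le\Sigma_n\le CI$. Then
\[
 \E\Bigl[W'\,\frac{\varphi_{\Sigma_n}(y)}{\varphi_I(y)}\,
 e^{O_L((1+|y|)/\sqrt{\log n})}\,\mathbf 1_{\GG_a}\Bigr]
 \longrightarrow\prod_{p=1}^m\mathsf z_{a,L}(\alpha_p),
\]
where $\mathsf z_{a,L}(\alpha)\in(0,\infty)$ depends only on $a$, $L$,
$\alpha$ and $\beta$.
\end{proposition}

\begin{proof}
Put $t=L^2/n$. The function $\log W'$ is the sum of
$\frac\beta2\iint\Re\Lambda'\,d\nu\,d\nu$ and
$(1-\frac\beta2)\int\Re\phi'\,d\nu$, where
\begin{align*}
 \Lambda'(x,x')&=\Lambda(x,x')-\Lambda(x+it,x')-\Lambda(x,x'+it)
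 +\Lambda(x+it,x'+it),\\
 \phi'(x)&=\Lambda(x,x)-\Lambda(x+it,x+it).
\end{align*}
By \eqref{eq:kernel} and Cauchy's estimate, the part of the double
integral cut out by $\chi_r(x)\chi_{r'}(x')$ is at most
\[
 C\log\Bigl(1+\frac t{\max(r,r')}\Bigr)[\nu]_r[\nu]_{r'}.
\]
A similar bound holds for the single integral. On $\GG_a^0$ these bounds
are summable, uniformly in $n$. So $|\log W'|\le C_L$ there, and
$\log W'$ is uniformly approximated by finitely many such parts.

By Lemma~\ref{lem:geometry}, $\Lambda'(x^*_p+u/n,x^*_q+u'/n)$ tends to
zero if $p\ne q$. If $p=q$, it tends to the corresponding double
difference of $\Lambda_p$, with step $iL^2$. The function $\phi'$
behaves in the same way. In the limit, therefore, $W'$ is a product of
$m$ functionals. The $p$-th functional depends only on $\alpha_p$,
$\beta$, $L$ and the $p$-th local process.

The event $\GG_a^0$ is also an intersection of conditions attached to
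the separate corners. By Proposition~\ref{prop:local}, the conditions
with $nr\notin[1/s,s]$ fail with a probability that tends to zero as
$s\to\infty$. Each remaining condition bounds a continuous functional of
a local process. Equality in such a bound has probability zero under
$\mathrm{Sine}_\beta$, except for countably many $a$.

Let $\mathsf z_{a,L}(\alpha_p)$ be the expectation, under
$\mathrm{Sine}_\beta$, of the $p$-th functional restricted to these
conditions. It is finite because the functional is bounded there. For
large $a$ it is positive, by Proposition~\ref{prop:tight}.

We next check uniform integrability in $y$. Apply Lemma~\ref{lem:jack}
with $M=0$ and $v=(\log n)^{-1/2}\sum_py^0_pu_p$, where $y^0\in\R^m$.
For large $n$, its right side is at most $e^{|y^0|^2/2}$. By
\eqref{eq:smoothing} and Markov's inequality,
\[
 \PP\bigl(\GG_a^0,\ |y-y^0|\le1\bigr)\le\exp\bigl(-\tfrac12|y^0|^2+2|y^0|\bigr).
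\]
Since $\varphi_{\Sigma_n}(y)/\varphi_I(y)\le C\exp((\frac12-c)|y|^2)$,
large values of $|y|$ make a uniformly small contribution.

Pass to a subsequence along which $\Sigma_n$ converges, and apply
Lemma~\ref{lem:independence}. The factor depending on $y$ is
asymptotically independent of the rest, and its limiting mean is $1$.
The limit is thus the same for every such subsequence.
\end{proof}

\part{Proofs of the main theorems}

\section{The asymptotic formula}\label{sec:proofs}

\begin{proof}[Proof of Theorems~\ref{thm:limit} and~\ref{thm:main}]
The existence of $\mathcal E(\eta,f)$ is
Proposition~\ref{prop:gauss}(i). Put
\[
 \mathsf r_n=\frac{\E W}{\Theta(1/n)}.
\]
By \eqref{eq:W}, it remains to prove that
$\mathsf r_n\to\prod_pc_\beta(\alpha_p)$.

Let $\eps>0$. By Proposition~\ref{prop:tight}, choose $a$ so that
$\PP_\eta(\GG_a)\ge e^{-\eps}$ for large $n$. Choose $a'$ to which both
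Proposition~\ref{prop:resampling} and Proposition~\ref{prop:reference}
apply. Then choose $L$ so large that the errors $o_L(1)$ in
Proposition~\ref{prop:resampling}, and in Lemma~\ref{lem:fibres}(ii) for
$\GG_{a'}$, are at most $\eps$. For large $n$,
\[
 e^{-2\eps}\,\E W\le
 \E\Bigl[W'\,\frac{W\Gamma}{W'\Gamma'}\,\mathbf 1_{\GG_{a'}}\Bigr]
 \le e^{\eps}\,\E W.
\]
Divide by $\Theta(1/n)$. Apply Lemma~\ref{lem:fibres}(ii),
Proposition~\ref{prop:reference} and Proposition~\ref{prop:gauss}(iii).
With $c^\eps(\alpha)=\mathsf z_{a',L}(\alpha)/\vartheta_L(\alpha)$, we
obtain
\begin{equation}\label{eq:sandwich}
 e^{-3\eps}\prod_pc^\eps(\alpha_p)\le\liminf_{n\to\infty}\mathsf r_n
 \le\limsup_{n\to\infty}\mathsf r_n\le e^{3\eps}\prod_pc^\eps(\alpha_p).
\end{equation}
The numbers $c^\eps(\alpha_p)$ are finite and positive, and $\eps$ is
arbitrary. So $\mathsf r_n$ converges to a limit in $(0,\infty)$. This
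proves Theorem~\ref{thm:limit}.

For each angle $\alpha$, take a lens of capacity one bounded by two
circular arcs that meet at interior angle $\pi\alpha$. Let
$c_\beta(\alpha)^2$ be the limit of $\mathsf r_n$ for this lens, with
$f=0$. The parameters $a'$ and $L$ can be chosen to work simultaneously
for $\eta$ and for the $m$ lenses with its angles. Applied to the
lenses, \eqref{eq:sandwich} shows that
$c^\eps(\alpha_p)\to c_\beta(\alpha_p)$ as $\eps\to0$. Applied to
$\eta$, it then gives $\lim\mathsf r_n=\prod_pc_\beta(\alpha_p)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:clt}]
Apply Theorem~\ref{thm:main} to $sf$, $s\in\R$, and to $0$. The Laplace
transform of $\sum_jf(\zeta_j)-n\int f\,d\mu$ converges to
$\exp(\mathcal E(\eta,sf)-\mathcal E(\eta,0))$. This exponent is the
limit, as $t\downarrow0$, of
\[
 s\ip{R_td^f}{(I+K_t)^{-1}R_td^0}
 +\frac{s^2}2\ip{R_td^f}{(I+K_t)^{-1}R_td^f}.
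\]
Since $d^f\in\HH$ and $K_t\to K$ strongly, the second inner product
tends to the stated variance. Hence the first also converges.
Convergence of the Laplace transforms on $\R$ implies convergence in
law.
\end{proof}

\section{Concluding remarks}

The constant term has two separate sources. The shape of the curve and
the weight $f$ enter through the Gaussian model, whose logarithmic
divergence is removed by the Mellin calculus. The discreteness of the
gas enters only through the factors $c_\beta(\alpha_p)$, one for each
corner.

Three questions are not settled here. First, the proof represents
$c_\beta(\alpha)$ as a limit of normalized $\mathrm{Sine}_\beta$
expectations, and we have no closed formula for it. Second, we obtain no
rate of convergence, because Lemma~\ref{lem:independence} is
qualitative. Third, the argument does not cover Fekete points, which
correspond to $\beta=\infty$. In that case the phases no longer
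fluctuate, and the separation of the corners would need a different
proof.

\begin{thebibliography}{99}

\bibitem{Am} Y. Ameur, \emph{Repulsion in low temperature
$\beta$-ensembles}, Comm.\ Math.\ Phys.\ \textbf{359} (2018), 1079--1089.

\bibitem{AB} V. V. Andrievskii and H.-P. Blatt, \emph{Discrepancy of
Signed Measures and Polynomial Approximation}, Springer, 2002.

\bibitem{BFG} F. Bekerman, A. Figalli and A. Guionnet, \emph{Transport
maps for $\beta$-matrix models and universality}, Comm.\ Math.\ Phys.\
\textbf{338} (2015), 589--619.

\bibitem{BS} C. Bellavita and G. Stylogiannis, \emph{A discrete Mellin
calculus in the Toeplitz algebra}, arXiv:2609.09453.

\bibitem{CJ} K. Courteaut and K. Johansson, \emph{Partition function for
the 2d Coulomb gas on a Jordan curve}, arXiv:2304.09726.

\bibitem{CJV} K. Courteaut, K. Johansson and F. Viklund, \emph{Planar
Coulomb gas on a Jordan arc at any temperature}, arXiv:2504.19887.

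\bibitem{Ja} S. Jaffard, \emph{Propri\'et\'es des matrices ``bien
localis\'ees'' pr\`es de leur diagonale et quelques applications}, Ann.\
Inst.\ H.\ Poincar\'e Anal.\ Non Lin\'eaire \textbf{7} (1990), 461--476.

\bibitem{JM} T. Jiang and S. Matsumoto, \emph{Moments of traces of
circular beta-ensembles}, Ann.\ Probab.\ \textbf{43} (2015), 3279--3336.

\bibitem{J88} K. Johansson, \emph{On Szeg\H{o}'s asymptotic formula for
Toeplitz determinants and generalizations}, Bull.\ Sci.\ Math.\
\textbf{112} (1988), 257--304.

\bibitem{J22} K. Johansson, \emph{Strong Szeg\H{o} theorem on a Jordan
curve}, arXiv:2110.11032.

\bibitem{JV} K. Johansson and F. Viklund, \emph{Coulomb gas and the
Grunsky operator on a Jordan domain with corners}, arXiv:2309.00308.

\bibitem{JW} K. Johansson and T. Wolfs, \emph{Limit theorems for Coulomb
gases on a Jordan curve in an external potential}, arXiv:2609.20675.

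\bibitem{Ki} R. Killip, \emph{Gaussian fluctuations for $\beta$
ensembles}, Int.\ Math.\ Res.\ Not.\ (2008), Art.\ ID rnn007.

\bibitem{KN} R. Killip and I. Nenciu, \emph{Matrix models for circular
ensembles}, Int.\ Math.\ Res.\ Not.\ (2004), no.\ 50, 2665--2701.

\bibitem{KS} R. Killip and M. Stoiciu, \emph{Eigenvalue statistics for
CMV matrices: from Poisson to clock via random matrix ensembles}, Duke
Math.\ J.\ \textbf{146} (2009), 361--399.

\bibitem{KP} T. G. Kurtz and P. Protter, \emph{Weak limit theorems for
stochastic integrals and stochastic differential equations}, Ann.\
Probab.\ \textbf{19} (1991), 1035--1070.

\bibitem{Le} R. S. Lehman, \emph{Development of the mapping function at
an analytic corner}, Pacific J.\ Math.\ \textbf{7} (1957), 1437--1449.

\bibitem{Mac} I. G. Macdonald, \emph{Symmetric Functions and Hall
Polynomials}, 2nd ed., Oxford University Press, 1995.

\bibitem{Me} Y. Meyer, \emph{Wavelets and Operators}, Cambridge
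University Press, 1992.

\bibitem{Pom} Ch. Pommerenke, \emph{Univalent Functions}, Vandenhoeck \&
Ruprecht, 1975.

\end{thebibliography}
\end{document}
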